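# DiPerna–Lions theory for rough paths: the sharp regularity threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf X$ be a weakly geometric $p$-rough path, with $p>1$ arbitrary. We prove that the differential equation and the transport equation driven by $\mathbf X$ on the torus are well posed when the vector fields multiplying $\mathbf X$ are divergence-free and belong only to $L^\infty\cap W^{p,1}$. There is a unique almost-everywhere flow, bounded weak solutions are unique and renormalized, and both depend continuously on the rough path. More precisely, it suffices that the bounded fields lie within $o(r^p)$ in $L^1$ of their mollifications at scale $r$. For every $p>1$ we show that uniqueness can fail when $o(r^p)$ is replaced by $O(r^p)$.

## 1. Introduction

Let $p>1$ and $N=\lfloor p\rfloor$. Let $\mathbf X$ be a continuous weakly geometric $p$-rough path over $\mathbb R^m$ on $[0,T]$. We study

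$$dY_t=b_t(Y_t)\,dt+\sum_{i=1}^m V_i(Y_t)\,d\mathbf X^i_t,\tag{RDE}$$

$$df+\operatorname{div}(bf)\,dt+\sum_{i=1}^m\operatorname{div}(V_if)\,d\mathbf X^i=0.\tag{PDE}$$

For divergence-free fields, (PDE) is the rough transport equation.

### 1.1 Previous results

Lyons [L] solved (RDE) for $V\in C^\gamma$ with $\gamma>p$. The endpoint $\gamma=p$ is treated in [Da, FV], and Davie [Da] showed that individual trajectories need not be unique below it. This is the rough counterpart of the Cauchy–Lipschitz theorem.

For ordinary equations, DiPerna and Lions [DL] showed that one *integrable* derivative suffices for the transport equation and for the almost-everywhere flow. Ambrosio [A] extended this to $BV$ fields, and Crippa and De Lellis [CDL] obtained quantitative estimates.

Bailleul and Gubinelli [BG] brought weak and renormalized solutions into rough path theory. The known uniqueness theorems for (PDE) all require bounded derivatives of $V$:

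| Source | Roughness | Assumption on $V$ |
|---|---|---|
| Bailleul–Gubinelli [BG] | $2\le p<3$ | $C^3_b$ or $W^{3,\infty}$ |
| Bellingeri–Djurdjevac–Friz–Tapia [BDFT] | all $p$ | $C_b^{2N+1}$ |
| Galeati–Leahy–Nilssen [GLN], with Sobolev drift | $2\le p<3$ | $C^3_b$ |
| Nilssen–Vean [NV], with Sobolev drift | all $p$ | $W^{N+1,\infty}$ |
| **This paper**, with Sobolev drift | all $p$ | $L^\infty\cap W^{p,1}$ |

The only earlier result I know that uses an integrable derivative of $V$ is in [BG]. It gives renormalization for $2\le p<3$ when $V,\operatorname{div}V\in C_b^2$ and $\nabla^3V\in L^1$. Even for smooth $V$, the construction of regular Lagrangian flows is raised as a problem in [GLN, §1.3] and described as missing in [NV, §1.1]. Results such as [MM] lower the Hölder exponent by exploiting the law of a particular random signal. Here $\mathbf X$ is arbitrary.

### 1.2 Definitions

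We work on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with normalized Lebesgue measure, and lift trajectories to $\mathbb R^d$. Let $S_r$ be convolution with $r^{-d}\zeta(\cdot/r)$, where $\zeta$ is real and $\hat\zeta\in C_c^\infty$ equals $1$ near $0$. Then

$$[u]_s=\|u\|_\infty+\sup_{r>0}r^{-s}\|u-S_ru\|_1$$

is a norm for $L^\infty\cap B^s_{1,\infty}$.

A **datum** is a triple $(V,b,\mathbf X)$ with $[V]_p+\int_0^T[b_t]_1\,dt<\infty$. Its **modulus** is the bounded function

$$\varepsilon(r)=r^{-p}\|V-S_rV\|_1+r^{-1}\int_0^T\|b_t-S_rb_t\|_1\,dt .$$

The datum is **admissible** if $\varepsilon(r)\to0$ as $r\to0$. Since $W^{s,1}\subset B^s_{1,\infty}$ and smooth functions are dense in $W^{s,1}$, this holds whenever

$$V\in L^\infty\cap W^{p,1},\qquad b\in L^1_t(L^\infty\cap W^{1,1}).$$

For non-integer $p$, $W^{p,1}$ means $B^p_{1,1}$. Such fields $V$ can be discontinuous when $d>p$.

Let $E$ be the space of functions $\phi$ on $\mathbb R^d$ with periodic gradient and

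$$\|\phi\|_E=\|\nabla\phi\|_\infty+\|\nabla^{N+1}\phi\|_1<\infty .$$

For a word $w=i_1\dots i_n$, put $V_w\phi=(V_{i_1}\cdot\nabla)\cdots(V_{i_n}\cdot\nabla)\phi$. If $1\le n\le N$, this is a sum of products of derivatives of $V$ and $\nabla\phi$ of total order at most $N-1$. It is integrable by the Gagliardo–Nirenberg inequality (14) below. For $I=[s,t]$ set

$$A_I\phi=\phi+\sum_{1\le|w|\le N}X^w_{st}\,V_w\phi+\int_s^tb_u\cdot\nabla\phi\,du .$$

A **clock** is a continuous increasing function $\omega$ on $[0,T]$. Every control is dominated by the increments of a clock.

**Definition.** A **flow** is a measurable map $(t,x)\mapsto Y_t(x)$, continuous in $t$ for a.e. $x$, with $Y_0=\mathrm{id}$ and $Y_t-\mathrm{id}$ periodic. We require $(Y_t)_\#dx\le L\,dx$ for some constant $L$, and

$$\|Y_t-(A_{[s,t]}\mathrm{id})\circ Y_s\|_1\le(\omega(t)-\omega(s))^\theta$$

for some clock $\omega$ and some $\theta>1$.

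A **weak solution** is a bounded family $(f_t)$ in $L^\infty(\mathbb T^d)$ such that, for some clock, some $\theta>1$ and all periodic $\phi\in E$,

$$|\langle f_t,\phi\rangle-\langle f_s,A_{[s,t]}\phi\rangle|\le(\omega(t)-\omega(s))^\theta\|\phi\|_E .$$

The first is Davie's definition, read in $L^1$. The second is the definition of [BG], with $E$ in place of their test space $W^{3,1}$. Writing the drift in the usual integrated form gives the same notions (see §2.1).

### 1.3 Results

**Theorem 1 (well-posedness).** *Let $(V,b,\mathbf X)$ be admissible, with $V$ and $b$ divergence-free.*

*(a) There is a flow $Y$, unique up to a null set of initial points. Each $Y_t$ is measure-preserving and invertible modulo null sets. The flows with different starting times satisfy $Y_{ut}\circ Y_{su}=Y_{st}$ a.e.*

*(b) For each $f_0\in L^\infty$ there is exactly one weak solution, namely $f_t=f_0\circ Y_t^{-1}$. In particular, $\beta(f)$ is a weak solution for every continuous $\beta$.*

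*(c) Let $(V^{(n)},b^{(n)},\mathbf X^{(n)})$ be divergence-free data with*

$$\sup_n\Big([V^{(n)}]_p+\int_0^T[b^{(n)}_t]_1dt+\|\mathbf X^{(n)}\|_{p\text{-var}}\Big)<\infty,\qquad\lim_{r\to0}\sup_n\varepsilon^{(n)}(r)=0 .$$

*Suppose $V^{(n)}\to V$ in $L^1_x$, $b^{(n)}\to b$ in $L^1_{t,x}$, and $\mathbf X^{(n)}\to\mathbf X$ uniformly. Then $\sup_t|Y^{(n)}_t-Y_t|\to0$ in measure. If also $f_0^{(n)}\to f_0$ in $L^1$, the weak solutions converge in $C([0,T];L^1)$.*

**Theorem 2 (sharpness).** *For every $p>1$ there is a divergence-free datum on $\mathbb T^4$ with two distinct weak solutions having the same initial value. Here $b$ is constant, $\mathbf X$ is $1/p$-Hölder, and*

$$V\in B^p_{1,\infty}\cap\bigcap_{s<p}C^s .$$

*Thus "$\varepsilon(r)\to0$" cannot be weakened to "$\varepsilon$ is bounded".*

**Theorem 3 (quantitative estimate).** *In Theorem 1, suppose $V\in L^\infty\cap B^p_{1,1}$ and $b\in L^1_t(L^\infty\cap B^1_{1,1})$. Then there is a periodic $g\ge0$ such that, for $x,\tilde x$ outside a null set,*

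$$\sup_t|Y_t(x)-Y_t(\tilde x)|\le e^{g(x)+g(\tilde x)}|x-\tilde x|,$$

$$\|g\|_1\le C\Big(1+\|\mathbf X\|^p_{p\text{-var}}+\int_0^T\|b_t\|_{L^\infty\cap B^1_{1,1}}dt\Big).$$

*The constant depends only on $d,m,p$ and $\|V\|_{L^\infty\cap B^p_{1,1}}$.*

Theorem 1(c) extends Lyons' universal limit theorem to Sobolev fields. For example, take fractional Brownian motion with $H>1/4$ and its lift [CQ]. Almost surely, and simultaneously for all divergence-free $V\in L^\infty\cap W^{s,1}$ with $s>1/H$, the DiPerna–Lions flows of the dyadic piecewise linear approximations converge in measure.

The advance over [BG, GLN, NV] lies in the regularity of $V$ and in the construction of the flow. Those papers also treat $\mathbb R^d$ and unbounded solutions, and [NV] treats non-factorized drivers. We do not address those settings.

### 1.4 Method

On time intervals of length about $r^p$ we compare a solution with the smooth flow of $S_rV$, and we do this at all scales at once. The main step is Proposition 5, a deterministic estimate for two arbitrary paths. It controls the logarithmic distance of [CDL] by an induction on dyadic intervals, with a weight that prevents any loss from one scale to the next. A discrete version of Ambrosio's superposition principle transfers the estimate to (PDE).

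The counterexample is a cascade in the spirit of Depauw [De]. It uses random shears and a two-point Lyapunov function, ideas found in [BCG]. Related uses of strong or multiscale shears appear in [ACS, HR].

## 2. The mollified flows

### 2.1 Normalization

Fix $\theta_0\in(1,(N+1)/p)$. We may assume $\theta\le\theta_0$ in both definitions. The clock of a datum is

$$t\mapsto t/T+\|\mathbf X\|^p_{p\text{-var};[0,t]}+\int_0^t[b_u]_1\,du .$$

Given finitely many data and solutions, add their clocks and use the sum, rescaled to $[0,1]$, as the time variable. The modulus $\varepsilon$ is unchanged, all remainders become $O(|t-s|^\theta)$, and

$$T=1,\qquad\|\mathbf X_{st}\|\le K|t-s|^{1/p},\qquad[V]_p\le K,\qquad[b_t]_1\le K\ \text{ for a.e. }t.\tag{1}$$

Here $\|\cdot\|$ is the Carnot–Carathéodory norm. The constant $K$ depends only on $[V]_p$ and the total increments of the clocks. We assume (1) from now on.

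To see that freezing the solution in the drift term is harmless, let $g=b_u\cdot\nabla\phi$. Then $\|g-S_rg\|_1\lesssim r^{1/2}\|\phi\|_E$ and $\|S_rg\|_E\lesssim r^{-N-1}\|\phi\|_E$ for $r\le1$. With either form of the drift, $|\langle f_u-f_s,\psi\rangle|\lesssim|u-s|^{1/p}\|\psi\|_E$. Optimizing in $r$ gives $|\langle f_u-f_s,g\rangle|\lesssim|u-s|^\alpha\|\phi\|_E$ for some $\alpha>0$, so the difference between the two forms is a remainder. The same argument applies to flows.

### 2.2 Facts about smooth coefficients

Let $\Phi$ be the flow on $\mathbb R^d$ of $dy=\beta\,dt+W\,d\mathbf Z$, where $W\in C_b^\infty$ and $\beta\in L^1_tC^k_b$ for all $k$. We use the following standard facts [FV, Chapters 10–11].

**(S1)** $\Phi$ is a flow of smooth diffeomorphisms, with inverses given by time reversal. It preserves measure if $W$ and $\beta$ are divergence-free. Uniformly in $(s,t,x)$, it is continuous in $(W,\beta)$, and in $\mathbf Z$ under uniform convergence with bounded $p$-variation.

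**(S2)** For each $k$ there is $k'$ such that $(W,\beta)\mapsto\Phi_{st}-\mathrm{id}$ is Lipschitz from bounded sets of $C_b^{k'}\times L^1_tC_b^{k'}$ to $C_b^k$. This holds uniformly for $\mathbf Z$ bounded in $p$-variation.

**(S3)** [FV, Corollary 10.15] If $\beta=0$ and $W$ is only bounded in $C_b^{N-1,1}$, then every solution satisfies
$$\Big|y_t-\sum_{|w|\le N}Z^w_{st}\,W_w\mathrm{id}(y_s)\Big|\le C\|\mathbf Z\|_{p\text{-var};[s,t]}^{N+1}.$$

Fact (S2) follows from the bounds on derivatives of flows, by treating the parameter of a segment of coefficients as an extra coordinate. The drift is included through the driftless flow $\Psi$: the map $\Psi_{su}^{-1}\circ\Phi_{su}$ solves the ODE with field $(\nabla\Psi_{su})^{-1}\beta_u\circ\Psi_{su}$. This also gives

$$\phi\circ\Phi_{st}-\phi\circ\Psi_{st}=\int_s^t\big[\beta_u\cdot\nabla(\phi\circ\Psi_{ut})\big]\circ\Phi_{su}\,du.\tag{2}$$

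### 2.3 One-step estimates

Put $q=2^{-1/p}\in(\tfrac12,1)$. Fix $\eta\in(0,\tfrac12]$ with $\nu:=q(1+\eta)<1$. Later we take $\eta$ smaller, depending only on $d,p,\theta$. For a large constant $M=M(K,\eta)$, set

$$r_j=Mq^j,\qquad V^j=S_{r_j}V,\qquad b^j=S_{r_j}b .$$

Let $\Phi^j_I$ be the smooth flow map of $(V^j,b^j,\mathbf X)$ over the interval $I$. Unless stated otherwise, constants depend only on $d,m,p,K,\eta$ and the order of differentiation.

Let $k_0\ge1$ be the value of $k'$ in (S2) for $k=1$, and let $R=3/(1-q)$. Define

$$|u|_{j,x}=\sum_{k=0}^{k_0}r_j^k\sup_{B(x,Rr_j)}|\nabla^ku|,$$

and let $|u|'_{j,x}$ be the same sum without the term $k=0$. For a pair $\mathbf x=(x,\tilde x)$, write $\Delta F(\mathbf x)=F(x)-F(\tilde x)$. Set

$$e^j_I(x)=|V^{j+1}-V^j|_{j,x}+r_j^{-1}\int_I|b_u^{j+1}-b_u^j|_{j,x}\,du,$$

$$a_j(\mathbf x)=(2q)^{-j}+|V^j|'_{j,x}+|V^j|'_{j,\tilde x}+r_j\operatorname{Lip}\big(V^j;\,B(x,Rr_j)\cup B(\tilde x,Rr_j)\big).$$

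Thus $e$ measures the effect of refining the coefficients, and $a$ measures the distortion in one step. Since $V$ is bounded, $a_j\le a^*$ for a constant $a^*$.

**Lemma 4.** *Let $|I|\le2^{-j}$, $F=\Phi^j_I$ and $\tilde F=\Phi^{j+1}_I$. Then*

$$|F-\mathrm{id}|\le\eta r_j,\qquad|\nabla F-\mathrm{Id}|\le\eta,\qquad|\nabla^kF|\le Cr_j^{1-k}\quad(k\ge2),\tag{3}$$

$$|\tilde F(x)-F(x)|\le Cr_je^j_I(x),\qquad|\Delta\tilde F(\mathbf x)-\Delta F(\mathbf x)|\le C\big(e^j_I(x)+e^j_I(\tilde x)\big)|x-\tilde x|,\tag{4}$$

$$|\nabla F(x)-\mathrm{Id}|\le Ca_j(\mathbf x),\qquad|\Delta F(\mathbf x)-(x-\tilde x)|\le Ca_j(\mathbf x)|x-\tilde x|.\tag{5}$$

*If $|x'-x|\le2r_j$ and $|\tilde x'-\tilde x|\le2r_j$, then with $\bar q=\max(q,1/(2q))<1$,*

$$a_{j+1}(\mathbf x')\le\bar q\,a_j(\mathbf x)+C\big(e^j_I(x)+e^j_I(\tilde x)\big).\tag{6}$$

*Proof.* Rescale space by $r_j$ around $x$. The fields become $V^j(x+r_j\,\cdot)$, which are bounded in every $C^k$. The driver has $p$-variation at most $K/M$ on $I$. The drift has $L^1_tC^k$ norm at most

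$$C_kK2^{-j}/r_j=C_kK(2q)^{-j}/M,$$

with $C_k$ independent of $M$. The same bounds hold for $V^{j+1},b^{j+1}$. Move the factor $1/M$ from the driver to the fields, and use (S2) to compare with zero coefficients. For large $M$ this gives (3).

In the rescaled picture, trajectories from $B(0,1)$ stay in $B(0,2)$. After a cutoff, (S2) therefore compares two flows on $B(0,1)$ in terms of the difference of their coefficients on $B(0,3)$. Compare $F$ with $\tilde F$, and with the driftless flow of the constant fields $V^j(x)$. On $B(x,r_j)$ we obtain

$$r_j^{-1}|\tilde F-F|+|\nabla\tilde F-\nabla F|\le Ce^j_I(x),$$

$$r_j^{-1}|F-\mathrm{id}-V^j(x)X_I|+|\nabla F-\mathrm{Id}|\le C\big(|V^j|'_{j,x}+(2q)^{-j}\big).\tag{7}$$

The term $(2q)^{-j}$ is absent when there is no drift.

If $|x-\tilde x|\le r_j$, then (4) and (5) follow from the mean value theorem. Otherwise apply the zeroth-order bounds at both points, and use $|V^j(x)-V^j(\tilde x)|\,|X_I|\le Ca_j(\mathbf x)|x-\tilde x|$.

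For (6), note that $B(x',Rr_{j+1})\subset B(x,(R-1)r_j)$, and likewise for $\tilde x$. Write $V^{j+1}=V^j+U$. Every term involving $V^j$ gains a factor $q$. To bound the Lipschitz constant of $U$, use $\nabla U$ for points at distance at most $r_j$, and $|U|$ for the other pairs. ∎

### 2.4 Defects

Let $\mathcal P_n(I)$ be the partition of $I$ into $2^n$ equal intervals, and let $\mathcal P_n=\mathcal P_n([0,1])$. For a path $y$ and an interval $I=[s,t]$ with $|I|\le2^{-j}$, define the **defect**

$$\rho^j_I(y)=r_j^{-1}|y_t-\Phi^j_I(y_s)| .$$

If $I_1,I_2$ are the two halves of $I$, then (3) and (4) give

$$\rho^j_I(y)\le\nu\big(\rho^{j+1}_{I_1}(y)+\rho^{j+1}_{I_2}(y)\big)+Ce^j_I(y_s).\tag{8}$$

A function $u$ with spectrum in a ball of radius $C/r_j$ is reproduced by convolution with a Schwartz kernel at scale $r_j$. Hence

$$\big\|\,|u|_{j,\cdot}\big\|_{L^\sigma}\le C\|u\|_{L^\sigma},\qquad1\le\sigma\le\infty.\tag{9}$$

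It follows that $\|e^j_I\|_1\le C2^{-j}$ and $\sum_{I\in\mathcal P_j}\|e^j_I\|_1\le C(\varepsilon(r_j)+\varepsilon(r_{j+1}))$. Define

$$\Sigma^j_I=\sum_{k\ge j}\nu^{k-j}\sum_{I'\in\mathcal P_{k-j}(I)}\|e^k_{I'}\|_1,\qquad\bar\varepsilon_j=\sum_{k\ge j}\nu^{k-j}\varepsilon(r_k).$$

Then

$$\Sigma^j_I\le C2^{-j},\qquad\sum_{I\in\mathcal P_j}\Sigma^j_I\le C\bar\varepsilon_j.\tag{10}$$

For admissible data, $\bar\varepsilon_j\to0$.

## 3. The pathwise stability estimate

For a path $y$ defined on the grid $2^{-J}\mathbb Z\cap[0,1]$, put

$$Q_J(y)=\sum_{j<J}\ \sum_{I=[s,t]\in\mathcal P_j}e^j_I(y_s)+\sum_{I\in\mathcal P_J}\rho^J_I(y).$$

**Proposition 5.** *For any two such paths $y,\tilde y$ and any grid time $t$,*

$$\log\frac{r_J+|y_t-\tilde y_t|}{r_J+|y_0-\tilde y_0|}\le C\big(1+Q_J(y)+Q_J(\tilde y)\big),$$

*where $C$ is independent of $J$.*

*Proof.* Put $|z|_J=r_J+|z|$ and

$$\mathsf d(z,z')=\log\Big(1+\frac{|z-z'|}{|z|_J}\Big).$$

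The inequality $|z'|_J\le|z|_J+|z-z'|$ gives

$$\mathsf d(z,z'')\le\mathsf d(z,z')+\mathsf d(z',z''),\qquad\log(|z'|_J/|z|_J)\le\mathsf d(z,z').$$

Write $\mathbf y_t=(y_t,\tilde y_t)$ and $z_t=y_t-\tilde y_t$. For $I=[s,t]\in\mathcal P_j$ with $j\le J$, set

$$\Theta_I=\mathsf d\big(\Delta\Phi^j_I(\mathbf y_s),z_t\big),\qquad\hat\Theta_I=\min(1,\Theta_I),\qquad a_I=a_j(\mathbf y_s).$$

For $j<J$, let $I_1=[s,u]$ and $I_2=[u,t]$ be the halves of $I$, and set

$$g_I=e^j_I(y_s)+e^j_I(\tilde y_s)+\rho^{j+1}_{I_1}(y)+\rho^{j+1}_{I_1}(\tilde y).$$

For $I\in\mathcal P_J$ we have $\Theta_I\le\rho^J_I(y)+\rho^J_I(\tilde y)$. Summing (8) over all intervals and using $\nu<1$, we get

$$\sum_Ig_I+\sum_{I\in\mathcal P_J}\Theta_I\le C\big(Q_J(y)+Q_J(\tilde y)\big).\tag{11}$$

**Step 1: the distortion contracts.** For $i=1,2$,

$$a_{I_i}\le\bar q\,a_I+Cg_I.\tag{12}$$

Indeed, if $g_I\le1$, then $|y_u-y_s|$ and $|\tilde y_u-\tilde y_s|$ are at most $2r_j$, so (6) applies. If $g_I>1$, use $a_{I_i}\le a^*$.

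**Step 2: $\Theta$ is almost subadditive.** We claim that

$$\Theta_I\le\Theta_{I_1}+\Theta_{I_2}+C_1a_I\hat\Theta_{I_1}+Cg_I.\tag{13}$$

Let $G=\Phi^{j+1}_{I_2}$, $\mathbf x=(\Phi^{j+1}_{I_1}(y_s),\Phi^{j+1}_{I_1}(\tilde y_s))$ and $z=x-\tilde x$. Then $\Delta G(\mathbf x)=\Delta\Phi^{j+1}_I(\mathbf y_s)$. The triangle inequality, (3) and (4) give

$$\Theta_I\le Cg_I+\mathsf d\big(\Delta G(\mathbf x),\Delta G(\mathbf y_u)\big)+\Theta_{I_2}.$$

Write $y_u=x+h$ and $\tilde y_u=\tilde x+\tilde h$. Then $|h|+|\tilde h|\le r_{j+1}g_I$ and $h-\tilde h=z_u-z$. Moreover,

$$\Delta G(\mathbf y_u)-\Delta G(\mathbf x)=\big[G(x+h)-G(x+\tilde h)\big]+\big[G(x+\tilde h)-G(x)-G(\tilde x+\tilde h)+G(\tilde x)\big].$$

By (6), $a_{j+1}(\mathbf x)\le a_I+Cg_I$. By (5) and $|\nabla^2G|\le C/r_{j+1}$, the first bracket has norm at most $(1+Ca_I+Cg_I)|z_u-z|$. The second has norm at most $C|\tilde h||z|/r_{j+1}\le Cg_I|z|$. Also, (3) and (5) give

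$$|z|_J\le(1+Ca_I+Cg_I)\,|\Delta G(\mathbf x)|_J .$$

Put $D=|z_u-z|/|z|_J$, so that $\Theta_{I_1}=\log(1+D)$. Since $a_I\le a^*$,

$$\begin{aligned}\mathsf d\big(\Delta G(\mathbf x),\Delta G(\mathbf y_u)\big)&\le\log\Big[(1+Cg_I)^2\big(1+(1+C_1a_I)D\big)\Big]\\&\le\Theta_{I_1}+C_1a_I\frac D{1+D}+Cg_I .\end{aligned}$$

As $D/(1+D)\le\hat\Theta_{I_1}$, this proves (13).

**Step 3: a weight absorbs the extra term.** Define

$$\chi(a)=\exp\Big(\frac{C_1(a^*-a)}{1-\bar q}\Big),\qquad B_I=\Theta_I+(\chi(a_I)-1)\hat\Theta_I .$$

Then $\Theta_I\le B_I\le C\Theta_I$. The function $\chi$ is decreasing and Lipschitz on $[0,\infty)$, so (12) gives

$$\chi(a_I)(1+C_1a_I)\le\chi(a_I)e^{C_1a_I}=\chi(\bar qa_I)\le\chi(a_{I_i})+Cg_I .$$

From (13) we also have $\hat\Theta_I\le(1+C_1a_I)\hat\Theta_{I_1}+\hat\Theta_{I_2}+Cg_I$. Combining these inequalities and using $\hat\Theta\le1$,

$$\begin{aligned}B_I&\le\Theta_{I_1}+\Theta_{I_2}+\big(\chi(a_I)(1+C_1a_I)-1\big)\hat\Theta_{I_1}+\big(\chi(a_I)-1\big)\hat\Theta_{I_2}+Cg_I\\&\le B_{I_1}+B_{I_2}+Cg_I .\end{aligned}$$

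Iterating,

$$\Theta_I\le C\sum_{I'\subseteq I}g_{I'}+C\sum_{I'\in\mathcal P_J,\ I'\subseteq I}\Theta_{I'}.$$

By (11), the sum of $\Theta_I$ over any family of non-overlapping dyadic intervals is therefore at most $C(Q_J(y)+Q_J(\tilde y))$.

**Step 4: conclusion.** By (5), $\mathsf d(z_s,z_t)\le Ca_I+\Theta_I$ for each dyadic $I=[s,t]$. This settles the case $t=1$.

For $t<1$, the interval $[0,t]$ is a non-overlapping union of left halves of intervals from one nested chain of dyadic intervals. By (12), the sum of $a_I$ along that chain is at most $C(1+\sum_Ig_I)$. The same bound holds for the sum over those halves. The triangle inequality and Step 3 finish the proof. ∎

## 4. Consistency of the mollified flows

**Lemma 6.** *For any datum and any interval with $|I|\le2^{-j}$:*

*(a) $\|\phi\circ\Phi^j_I-A_I\phi\|_1\le C2^{-j\theta_0}\|\phi\|_E$ for all $\phi\in E$;*

*(b) $\|\nabla^{N+1}\Phi^j_I\|_1\le C(1+\eta)^j$.*

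*Proof.* Put $r=r_j$ and $I=[s,t]$. Write $\alpha\lessapprox\beta$ if $\alpha\le C_\delta r^{-\delta}\beta$ for every $\delta>0$. It suffices to bound the two left-hand sides, in this sense, by $r^{N+1}\|\phi\|_E$ and by $1$. By mollification and homogeneity we may assume that $\phi$ is smooth and $\|\phi\|_E\le1$.

We use the Gagliardo–Nirenberg inequality

$$\|\nabla^ku\|_{n/k}\le C\|u\|_\infty^{1-k/n}\|\nabla^nu\|_1^{k/n},\qquad0\le k\le n.\tag{14}$$

Together with Hölder's inequality, it bounds in $L^1$ any product of derivatives of total order $n$. Bernstein's inequality and a dyadic sum give, for $k\ge0$,

$$\|\nabla^{N+k}V^j\|_1\lessapprox r^{-k},\qquad\|\nabla^{1+k}b^j_u\|_1\lessapprox r^{-k}.\tag{15}$$

Let $A^j_I$ be the operator $A_I$ built from $V^j$ and $b^j$.

**Step 1: the driftless flow.** Let $\Psi$ be the flow of $(V^j,0,\mathbf X)$. Following [FV], choose a Lipschitz path of length $\|\mathbf X_{st}\|\le Kr/M$ whose step-$N$ signature is $\mathbf X_{st}$. Let $\hat\Psi$ be the ODE flow map of $V^j$ along that path. Both flows satisfy (3), including at intermediate times.

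Taylor's formula along the ODE, the Jacobian bound from (3), and (14)–(15) give

$$\Big\|\phi\circ\hat\Psi-\sum_{|w|\le N}X^w_{st}V^j_w\phi\Big\|_1\le Cr^{N+1}\max_{|w|=N+1}\|V^j_w\phi\|_1\lessapprox r^{N+1}.$$

To compare $\hat\Psi$ with $\Psi_{st}$, put

$$\mu(x)=r+\max_{1\le k\le N}\Big(r^k\sup_{B(x,r)}|\nabla^kV^j|\Big)^{1/k}\le C .$$

On $B(0,\mu)$, the fields $y\mapsto V^j(x+ry/\mu)$ have bounded derivatives up to order $N$. By Whitney's theorem they extend to $\mathbb R^d$ with a $C_b^{N-1,1}$ bound independent of $\mu$. Both rescaled trajectories stay in this ball, and both rescaled drivers have $p$-variation at most $C\mu$. Apply (S3) to each and scale back:

$$|\Psi_{st}(x)-\hat\Psi(x)|\le C(r/\mu)\mu^{N+1}=Cr\mu(x)^N .$$

By (9), (14) and (15), $\int\mu^N\lessapprox r^N$. Hence $\|\phi\circ\Psi_{st}-\phi\circ\hat\Psi\|_1\lessapprox r^{N+1}$.

**Step 2: the drift.** If $F$ satisfies (3), the maps on the segment from $\mathrm{id}$ to $F$ are diffeomorphisms with Jacobians bounded below. Hence $\|g\circ F-g\|_1\le Cr\|\nabla g\|_1$.

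By (7) and (9), $\|\nabla\Psi_{ut}-\mathrm{Id}\|_1\le Cr\|\nabla V^j\|_1\lessapprox r$. Therefore $\|\nabla(\phi\circ\Psi_{ut})-\nabla\phi\|_1\lessapprox r$. Since also $\|\nabla(b^j_u\cdot\nabla\phi)\|_1\lessapprox1$,

$$\big\|[b^j_u\cdot\nabla(\phi\circ\Psi_{ut})]\circ\Phi^j_{su}-b^j_u\cdot\nabla\phi\big\|_1\lessapprox r .$$

As $|I|\le Cr^N$, formula (2) and Step 1 yield

$$\|\phi\circ\Phi^j_I-A^j_I\phi\|_1\lessapprox r^{N+1}.\tag{16}$$

**Step 3: removing the mollification.** Let $U=V^{j+1}-V^j$. Then $\|\nabla^kU\|_\infty\le Cr^{-k}$ and $\|\nabla^kU\|_1\le Cr^{N-k}$. By interpolation, $\|\nabla^kU\|_{N/l}\le Cr^{l-k}$ for $0\le l\le N$.

For $1\le|w|=n\le N$, the difference $V^{j+1}_w\phi-V^j_w\phi$ is a sum of terms

$$\nabla^kU\prod_i\nabla^{k_i}u_i,\qquad u_i\in\{V^j,V^{j+1},\nabla\phi\},\qquad k+\sum_ik_i=n-1 .$$

Estimate $\nabla^{k_i}u_i$ in $L^{N/k_i}$, and $\nabla^kU$ in $L^{N/l}$ with $l=N+1-n+k$. Each term is $\lessapprox r^{N+1-n}$ in $L^1$. Summing over finer scales gives $\|V_w\phi-V^j_w\phi\|_1\lessapprox r^{N+1-n}$.

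Since $|X^w_{st}|\le Cr^n$ and $\|b_u-b^j_u\|_1\le Kr$, we get $\|A_I\phi-A^j_I\phi\|_1\lessapprox r^{N+1}$. With (16), this proves (a).

**Step 4: proof of (b).** Let $H=\Phi^j_I-A^j_I\mathrm{id}$. By (16) and (3), $\|H\|_1\lessapprox r^{N+1}$ and $\|\nabla^kH\|_1\le C_kr^{1-k}$ for $k\ge2$. Interpolation gives

$$\|\nabla^{N+1}H\|_1\lessapprox r^{-N(N+1)/k}$$

for every large $k$, so $\|\nabla^{N+1}H\|_1\lessapprox1$. Finally, by (14) and (15),

$$\|\nabla^{N+1}A^j_I\mathrm{id}\|_1\le C\sum_{n=1}^Nr^n\|\nabla^{N+n}V^j\|_1+\int_I\|\nabla^{N+1}b^j_u\|_1du\lessapprox1 .\qquad∎$$

## 5. Flows

**Lemma 7.** *Let $Y$ be a flow for a datum, and suppose $1+\eta<2^{\theta-1}$. Then for $|I|\le2^{-j}$,*

$$\|\rho^j_I(Y)\|_1\le CL\,\Sigma^j_I\le CL\,2^{-j}.\tag{17}$$

*The constant does not depend on the size of the remainder in the definition of $Y$.*

*Proof.* By the definition of a flow and Lemma 6(a), $\|\rho^\ell_{I'}(Y)\|_1\le C_Y2^{-\ell\theta}/r_\ell$ whenever $|I'|\le2^{-\ell}$. Iterate (8) down to level $\ell$ and integrate. The $e$-terms contribute at most $CL\Sigma^j_I$. The remaining defects contribute

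$$O\big(\nu^\ell2^{\ell(1-\theta)}q^{-\ell}\big)=O\big((1+\eta)^\ell2^{\ell(1-\theta)}\big),$$

which tends to $0$. ∎

By (10) and (17),

$$\|Q_J(Y)\|_1\le CL\sum_{j\le J}\bar\varepsilon_j .\tag{18}$$

For admissible data the right-hand side is $o(J)$.

Let $\operatorname{osc}_J(y)$ be the largest oscillation of a continuous path $y$ on an interval of $\mathcal P_J$. Dyadic chaining gives

$$\operatorname{osc}_J(y)\le2\sum_{j>J}r_j\Big(1+\sum_{I\in\mathcal P_j}\rho^j_I(y)\Big),\qquad\text{so}\qquad\|\operatorname{osc}_J(Y)\|_1\le CLr_J.\tag{19}$$

**Uniqueness.** Let $Y,\tilde Y$ be flows for an admissible datum. For dyadic $t$ and $\alpha>0$, Proposition 5 and (18) give

$$\big|\{|Y_t-\tilde Y_t|>\alpha\}\big|\le\frac{o(J)}{\log(1+\alpha/r_J)}\longrightarrow0,$$

because the denominator grows linearly in $J$. By continuity in time, $Y=\tilde Y$ a.e.

**A Cauchy estimate.** Call a flow *standard* if it preserves measure and satisfies the definition with $\theta=\theta_0$ and a multiple of its datum's clock. Take a sequence of data as in Theorem 1(c), and suppose that they have standard flows $Y^{(n)}$. Let $\bar\varepsilon^*_j\to0$ be defined from the modulus $\varepsilon+\sup_n\varepsilon^{(n)}$.

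Given $n$ and $n'$, normalize time using these two data and the limit datum. The constants $K$ and $M$ can be taken independent of $n,n'$. For fixed $J$, (S1) shows that the mollified flows $\Phi^{J,(n)}_{st}$ converge to $\Phi^J_{st}$, uniformly in $(s,t,x)$.

Apply Lemma 7 to the $n$-th datum, and then replace $\Phi^{J,(n)}$ by $\Phi^J$ in the $2^J$ defects. With $Q_J$ formed from the limit datum, we obtain for all large $n$

$$\|Q_J(Y^{(n)})\|_1\le1+C\sum_{j\le J}\bar\varepsilon^*_j .$$

Proposition 5 and (19) now give

$$\limsup_{n,n'\to\infty}\Big|\Big\{\sup_t|Y^{(n)}_t-Y^{(n')}_t|>3\alpha\Big\}\Big|\le\frac{o(J)}{\log(1+\alpha/r_J)}+\frac{Cr_J}\alpha .$$

Let $J\to\infty$. The sequence is Cauchy in measure, uniformly in time.

**Existence.** Apply this to the data $(S_{1/n}V,S_{1/n}b,\mathbf X)$. Their norms and moduli are at most a constant times those of the original datum. Their coefficients have bounded spectrum, so their mollified flows coincide with their classical flows for large $j$. By Lemma 6(a), these classical flows are standard.

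The limit $Y$ is continuous in time and preserves measure. By (17), (S1) and Fatou's lemma,

$$\|Y_t-\Phi^j_{[s,t]}\circ Y_s\|_1\le Cr_j2^{-j}\qquad\text{for }t-s\le2^{-j}.\tag{20}$$

Choose $j$ with $2^{-j-1}<t-s\le2^{-j}$. Since $\theta_0<1+1/p$, (20) and Lemma 6(a) show that $Y$ is a standard flow.

**Stability and the flow property.** We now know that the flow of every admissible divergence-free datum is standard. Interlace the sequence in Theorem 1(c) with the constant sequence given by the limit datum. The Cauchy estimate then proves convergence of the flows.

By Lusin's theorem, composition of measure-preserving maps is continuous for convergence in measure. So the flow property passes to the limit from the classical flows. Their inverses converge too, by the same argument applied to the time-reversed datum. Hence $Y_t$ is invertible modulo null sets. This proves Theorem 1(a) and the first assertion of 1(c).

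**Proof of Theorem 3.** Suppose first that $\|\mathbf X\|^p_{p\text{-var}}+\int\|b_t\|_{L^\infty\cap B^1_{1,1}}dt\le1$. The Littlewood–Paley characterization of Besov spaces gives $\sum_j\varepsilon(r_j)\le C$, and so $\sum_j\bar\varepsilon_j\le C$. By (10) and (17), the function

$$g=C\Big(1+\sum_{j\ge0}\ \sum_{I=[s,t]\in\mathcal P_j}\big(e^j_I\circ Y_s+\rho^j_I(Y)\big)\Big)$$

has bounded $L^1$ norm. It dominates $C(1+Q_J(Y))$ for every $J$. Apply Proposition 5 to $Y(x)$ and $Y(\tilde x)$, and let $J\to\infty$.

In general, split $[0,T]$ into at most $1+\|\mathbf X\|^p_{p\text{-var}}+\int\|b_t\|_{L^\infty\cap B^1_{1,1}}dt$ intervals $[t_k,t_{k+1}]$ of this kind. Take $g=\sum_kg_k\circ Y_{t_k}$ and use the flow property. ∎

## 6. The transport equation

**Existence.** Let $f_t=f_0\circ Y_t^{-1}$ and $I=[s,t]$. Then

$$\langle f_t,\phi\rangle-\langle f_s,A_I\phi\rangle=\big\langle f_0,\ \phi\circ Y_t-(A_I\phi)\circ Y_s\big\rangle .$$

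By (20) and Lemma 6(a),

$$|\langle f_t,\phi\rangle-\langle f_s,A_I\phi\rangle|\le C\|f_0\|_\infty|t-s|^{\theta_0}\|\phi\|_E .\tag{21}$$

The constant depends on the datum only through $K$.

For uniqueness we need an Eulerian version of Lemma 7.

**Lemma 8.** *Let $f$ be a weak solution, and put*

$$D^j_I(\phi)=\langle f_t,\phi\rangle-\langle f_s,\phi\circ\Phi^j_I\rangle,\qquad I=[s,t].$$

*If $\eta$ is small enough in terms of $d,p,\theta$, then for $|I|\le2^{-j}$ and smooth periodic $\phi$,*

$$|D^j_I(\phi)|\le C\|f\|_\infty\,r_j\,\Sigma^j_I\,\|\nabla\phi\|_\infty .$$

*Proof.* We first bound compositions in $E$. Let $F=\Phi^k_{I'}$ with $|I'|\le2^{-k}$, and expand $\nabla^{N+1}(\psi\circ F)$ by the chain rule. By (3), the term containing $\nabla^{N+1}\psi$ has $L^1$ norm at most $(1+c\eta)\|\nabla^{N+1}\psi\|_1$, where $c=c(d,N)$.

The other terms have the form

$$(\nabla^l\psi\circ F)\prod_{i=1}^l\nabla^{k_i}F,\qquad1\le l\le N,\qquad\sum_ik_i=N+1 .$$

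Apply (14) to $\nabla\psi$ and $\nabla F$. With $\sigma=(l-1)/N<1$, such a term has $L^1$ norm at most

$$C\|\nabla^{N+1}\psi\|_1^\sigma\big(\|\nabla\psi\|_\infty\|\nabla^{N+1}F\|_1\big)^{1-\sigma}.$$

Young's inequality and Lemma 6(b) give the first of the following bounds, and (3) gives the second:

$$\begin{aligned}\|\nabla^{N+1}(\psi\circ F)\|_1&\le(1+(c+1)\eta)\|\nabla^{N+1}\psi\|_1+C(1+\eta)^k\|\nabla\psi\|_\infty,\\\|\nabla(\psi\circ F)\|_\infty&\le(1+\eta)\|\nabla\psi\|_\infty.\end{aligned}\tag{22}$$

Next, with $I_1,I_2$ the halves of $I$, we have the identity

$$D^j_I(\phi)=D^{j+1}_{I_2}(\phi)+D^{j+1}_{I_1}(\phi\circ\Phi^{j+1}_{I_2})+\langle f_s,\ \phi\circ\Phi^{j+1}_I-\phi\circ\Phi^j_I\rangle .$$

Iterate it down to level $\ell$. Each test function at level $k$ has the form $\psi=\phi\circ F_{j+1}\circ\dots\circ F_k$, where $F_i$ is either the identity or a map $\Phi^i_{I'}$ with $|I'|\le2^{-i}$. Thus $\|\nabla\psi\|_\infty\le(1+\eta)^{k-j}\|\nabla\phi\|_\infty$. Since $r_k(1+\eta)^{k-j}=r_j\nu^{k-j}$, (4) shows that the bracket terms sum to at most

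$$C\|f\|_\infty r_j\Sigma^j_I\|\nabla\phi\|_\infty .$$

By (22), the test functions at level $\ell$ satisfy $\|\psi\|_E\le C_\phi(1+c'\eta)^\ell$, where $c'=c'(d,N)$. By the definition of a weak solution and Lemma 6(a), the remaining $2^{\ell-j}$ terms $D^\ell_{I'}(\psi)$ sum to

$$O\big(2^{\ell(1-\theta)}(1+c'\eta)^\ell\big).$$

This tends to $0$ if $1+c'\eta<2^{\theta-1}$. ∎

**Uniqueness.** Let $f$ be a weak solution. Constants are solutions, and testing with $\phi=1$ shows that mass is conserved. After adding a constant and rescaling, we may assume that every $f_t$ is a probability density.

By Lemma 8, (10) and Kantorovich–Rubinstein duality,

$$\sum_{I=[s,t]\in\mathcal P_J}W_1\big(f_t,(\Phi^J_I)_\#f_s\big)\le C\|f\|_\infty r_J\bar\varepsilon_J .$$

Glue the optimal couplings into a Markov chain $y$ on the grid $2^{-J}\mathbb Z\cap[0,1]$, with marginals $f_t$. Lift it to $\mathbb R^d$ by choosing at each step the representative of $y_t$ nearest to $\Phi^J_I(y_s)$. Then $\mathbb E\sum_{I\in\mathcal P_J}\rho^J_I(y)\le C\|f\|_\infty\bar\varepsilon_J$. The marginals are bounded, so

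$$\mathbb E\,Q_J(y)\le C\|f\|_\infty\sum_{j\le J}\bar\varepsilon_j=o(J).$$

By (18), the same holds for $\tilde y_t=Y_t(y_0)$. For dyadic $t$ and $\alpha>0$, Proposition 5 gives

$$\mathbb P(|y_t-\tilde y_t|>\alpha)\le\frac{o(J)}{\log(1+\alpha/r_J)}\longrightarrow0 .$$

On the torus, the laws of $y_t$ and $\tilde y_t$ are $f_t$ and $(Y_t)_\#f_0$. Neither depends on $J$, so they are equal. Both are weakly continuous in $t$, so they agree at all times. This proves Theorem 1(b).

**Stability.** The path $f$ is weakly continuous with constant $L^2$ norm, so $\{f_t\}$ is compact in $L^1$. Since $Y^{(n)}_t$ preserves measure,

$$\|f^{(n)}_t-f_t\|_1\le\|f^{(n)}_0-f_0\|_1+\|f_t\circ Y_t-f_t\circ Y^{(n)}_t\|_1 .$$

Approximating $\{f_t\}$ by finitely many continuous functions shows that the last term tends to $0$ uniformly in $t$. This completes the proof of Theorem 1. ∎

**Remark.** The proof of uniqueness of the flow used no assumption on the divergences. If $\operatorname{div}V=0$ and $\operatorname{div}b\in L^1_tL^\infty_x$, the mollified flows have Jacobians bounded above and below. The same proofs then give a unique flow and a unique weak solution $(Y_t)_\#f_0$. In the uniqueness argument one adds a multiple of $(Y_t)_\#1$ instead of a constant.

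## 7. Proof of Theorem 2

Let $\Lambda$ be a large even integer, depending only on $p$. Put $\lambda_n=\Lambda^n$ and $h_n=\pi/\lambda_n$.

### 7.1 A rough path that resonates at every scale

Let $\mathsf a$ and $\mathsf c$ be steps of length $h$ in the directions $e_1$ and $e_2$ of $\mathbb R^2$. Define lattice paths by

$$\gamma_0=\mathsf c,\qquad\gamma_{k+1}=\mathsf a\,\gamma_k\,\mathsf a^{-1}\gamma_k^{-1}.$$

The loop $\gamma_N$ has a number $L_0$ of steps that depends only on $N$. It is a commutator of length $N+1$, so its step-$N$ signature is trivial. If it starts where $X^1=x$, induction on $k$ gives

$$\int_{\gamma_N}e^{i\lambda X^1}dX^2=h\,e^{i\lambda x}(e^{i\lambda h}-1)^N.\tag{23}$$

Let $X^{(0)}$ be a single step of length $\pi$ in the direction $e_1$. To obtain $X^{(n)}$, replace each step of $X^{(n-1)}$ by $k_n$ copies of $\gamma_N$ with $h=h_n$, followed by the old step cut into $\Lambda$ pieces. Run each path at constant speed on $[0,1]$. The number of steps is $P_n=P_{n-1}(\Lambda+k_nL_0)$, with $P_0=1$.

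Choose the least $k_n$ for which $P_n\ge\lambda_n^p$. For large $\Lambda$, induction gives

$$\lambda_n^p\le P_n\le2\lambda_n^p,\qquad\tfrac12\lambda_n^p\le L_0k_nP_{n-1}\le2\lambda_n^p.\tag{24}$$

For $l\ge n$, the step-$N$ lifts of $X^{(l)}$ and $X^{(n)}$ agree at all multiples of $1/P_n$. Their increments between consecutive such times have norm $h_n\asymp P_n^{-1/p}$. The ratios $P_n/P_{n-1}$ are bounded, so chaining shows that the lifts are uniformly $1/p$-Hölder. They therefore converge uniformly to a $1/p$-Hölder weakly geometric rough path $\mathbf X$.

Choose smooth bumps $\chi_{n,1},\chi_{n,2}\ge0$ with integral $1$ on $\mathbb R$, by translating and rescaling one fixed bump to width comparable to $n^{-2}$. Give them disjoint supports in $(\frac14,\frac34)$, ordered from left to right as

$$\dots,\ \chi_{n+1,1},\ \chi_{n+1,2},\ \chi_{n,1},\ \chi_{n,2},\ \dots$$

**Lemma 9.** *For $|\tau|<1/4$ and $\sigma\in\{1,2\}$, the limit*

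$$\kappa_{n,\sigma}(\tau)=\lim_{l\to\infty}\lambda_n^{1-p}\int_0^1\chi_{n,\sigma}(\tau+t)\,e^{i\lambda_nX^{(l),1}_t}\,dX^{(l),2}_t$$

*exists. For all large $n$, uniformly in $\tau$, it satisfies $c\le|\kappa_{n,\sigma}(\tau)|\le C$, where $c,C>0$ depend only on $p$.*

*Proof.* Write $\chi=\chi_{n,\sigma}$, and let $\mathcal I_l$ be the integral. The speed of $X^{(n-1)}$ is $P_{n-1}h_{n-1}$, so

$$|\mathcal I_{n-1}|\le2\pi\Lambda^{1-p}\lambda_n^{p-1}.$$

For $l\ge n$, freeze $\chi$ at the times $t_k=k/P_{l-1}$. Since $\|\chi'\|_\infty\le Cn^4$, formula (23) gives

$$\mathcal I_l-\mathcal I_{l-1}=k_lh_l(e^{i\lambda_nh_l}-1)^N\sum_k\chi(\tau+t_k)\,e^{i\lambda_nX^1_{t_k}}+O_\Lambda(n^4/\lambda_l).$$

Also $\sum_k\chi(\tau+t_k)=P_{l-1}(1+o(1))$ as $n\to\infty$, uniformly in $l\ge n$ and $\tau$.

For $l=n$, all the phases equal $1$ because $\Lambda$ is even, and $e^{i\lambda_nh_n}-1=-2$. By (24), the main term has modulus comparable to $\lambda_n^{p-1}$, with constants depending only on $N$.

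For $l>n$, the main term has modulus at most $C_N\lambda_n^{p-1}\Lambda^{-(l-n)(N+1-p)}$. Since $1<p<N+1$, the term $l=n$ dominates the sum of all the others when $\Lambda$ is large. ∎

### 7.2 The vector fields

Use coordinates $(\tau,\xi,x_1,x_2)$ on $\mathbb T^4$. Let $\alpha_{n,\sigma},\beta_{n,\sigma}$ be independent uniform angles. For constants $\mathsf A\ge1$ and $n_0$ chosen below, set

$$b=\partial_\tau,\qquad V_1=\partial_\xi,\qquad V_2=\mathsf A\sum_{n\ge n_0}U_n,$$

where

$$\begin{aligned}U_n=\lambda_n^{-p}\big[\,&\chi_{n,1}(\tau)\cos(\lambda_n\xi+\alpha_{n,1})\sin(\lambda_nx_2+\beta_{n,1})\,\partial_{x_1}\\+\,&\chi_{n,2}(\tau)\cos(\lambda_n\xi+\alpha_{n,2})\sin(\lambda_nx_1+\beta_{n,2})\,\partial_{x_2}\big].\end{aligned}$$

These fields are divergence-free. We have $\|\nabla^kU_n\|_\infty\le C_kn^2\lambda_n^{k-p}$, so the series converges in $C^s$ for every $s<p$. We also have $\|\nabla^kU_n\|_1\le C_k\lambda_n^{k-p}$, so

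$$\sum_n\|U_n-S_rU_n\|_1\le C\sum_n\lambda_n^{-p}\min\big(1,(r\lambda_n)^{N+1}\big)\le Cr^p .$$

Thus $V$ and its truncations $V^{(n)}$, which keep only $U_{n_0},\dots,U_n$, satisfy (1) with a common $K$. Let $Y^{(n)}$ be the classical flow of the smooth datum $(V^{(n)},b,\mathbf X)$. By (S1), it is also the flow given by Theorem 1.

### 7.3 Nearby points separate

Start two particles at $(\tau,\xi,x)$ and $(\tau,\xi,x+\lambda_n^{-1}e_1)$, with $|\tau|<1/4$. Under $Y^{(n)}$ they cross the layers $k=n,n-1,\dots,n_0$ in that order.

Compute along $X^{(l)}$ and pass to the limit using (S1). Crossing the support of $\chi_{k,1}$ leaves $x_2$ fixed and adds to $x_1$ the amount

$$\mathsf A\lambda_k^{-1}\operatorname{Re}\big(e^{i(\lambda_k\xi+\alpha_{k,1})}\kappa_{k,1}(\tau)\big)\sin(\lambda_kx_2+\beta_{k,1}).$$

Crossing the support of $\chi_{k,2}$ acts in the same way with the coordinates exchanged.

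Let $z$ be $\lambda_k$ times the separation just before layer $k$. The corresponding quantity for layer $k-1$ is $z'/\Lambda$, where

$$z_1'=z_1+2\mathsf A|\kappa_{k,1}|\Gamma_1\sin(z_2/2),\qquad z_2'=z_2+2\mathsf A|\kappa_{k,2}|\Gamma_2\sin(z_1'/2).$$

Conditionally on all earlier shears, each $\Gamma_\sigma$ is distributed as $\Gamma=\cos\alpha\cos\beta$, with $\alpha,\beta$ independent uniform angles.

The bound $\sup_u\mathbb P(|u+\cos\beta|\le\delta)\le C\sqrt\delta$ gives $\mathbb E|u+v\cos\beta|^{-1/4}\le C\max(|u|,|v|)^{-1/4}$. Conditioning on $\alpha$, we deduce

$$\mathbb E|u+v\Gamma|^{-1/4}\le C\max(|u|,|v|)^{-1/4}.$$

Suppose $|z|\le c_{\mathsf A}$, where $c_{\mathsf A}$ is so small that $|z_2|\le1$ and $|z_1'|\le1$. Applying the last inequality twice, together with Lemma 9,

$$\mathbb E|z'|^{-1/4}\le\mathbb E|z_2'|^{-1/4}\le C\mathsf A^{-1/4}\,\mathbb E|z_1'|^{-1/4}\le C\mathsf A^{-1/4}|z|^{-1/4}.$$

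If instead $|z|>c_{\mathsf A}$, then $|z'|\ge c_{\mathsf A}(1+C\mathsf A)^{-2}$. Fix $\mathsf A$ so large that $C(\Lambda/\mathsf A)^{1/4}\le\frac12$. In both cases,

$$\mathbb E\big[\,|z'/\Lambda|^{-1/4}\ \big|\ \text{earlier layers}\big]\le\tfrac12|z|^{-1/4}+C_{\mathsf A}.$$

Now fix $n_0$ so large that Lemma 9 applies for $n\ge n_0$ and the final separation $\delta_n$ is always at most $1$. This is possible because layer $k$ moves points by at most $C\mathsf A/\lambda_k$.

Initially $|z|=1$, so iteration gives $\sup_n\mathbb E\,\delta_n^{-1/4}<\infty$. By Jensen's inequality, $\mathbb E\,\delta_n^2\ge c>0$, uniformly in $n$ and in the starting point with $|\tau|<1/4$.

Let $G=(\cos x_1,\sin x_1,\cos x_2,\sin x_2)$. Integrating over starting points gives

$$\mathbb E\,\big\|G\circ Y^{(n)}_1(\cdot+\lambda_n^{-1}e_{x_1})-G\circ Y^{(n)}_1\big\|_2^2\ge c'>0\qquad\text{for all }n\ge n_0 .$$

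If $\{G\circ Y^{(n)}_1\}_n$ were almost surely precompact in $L^2$, the left-hand side would tend to $0$ by dominated convergence. We can therefore fix the angles, and a component $g$ of $G$, so that $\{g\circ Y^{(n)}_1\}_n$ is not precompact.

Along a subsequence, $g\circ Y^{(n)}_1$ then converges weakly but not strongly to some $f_0\in L^\infty$. All these functions have $L^2$ norm $\|g\|_2$, so

$$\|f_0\|_2<\|g\|_2 .$$

### 7.4 Two solutions

Consider the two weak solutions of the truncated equation

$$f^{(n)}_t=g\circ Y^{(n)}_1\circ(Y^{(n)}_t)^{-1},\qquad\tilde f^{(n)}_t=f_0\circ(Y^{(n)}_t)^{-1}.$$

They satisfy (21) with a constant independent of $n$, so they are weakly equicontinuous in time. Along a further subsequence they converge weak-$*$, for every $t$, to limits $f_t$ and $\tilde f_t$.

Since $V^{(n)}\to V$ in $C^{N-1}$, we have $A^{(n)}_I\phi\to A_I\phi$ in $L^1$ for each periodic $\phi\in E$. Hence $f$ and $\tilde f$ satisfy (21) for the datum $(V,b,\mathbf X)$. Both are weak solutions starting from $f_0$, and

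$$\|\tilde f_1\|_2\le\|f_0\|_2<\|g\|_2=\|f_1\|_2 .$$

They are therefore distinct. ∎
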